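\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gl}{\mathcal{G}^{\rm lam}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\hS}{\widehat{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{center}
{\LARGE\bf Polycrystals Saturating the Lower Trace Bound:\\[2mm]
Compactness, Optimal Bounds and Applications}\\[5mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
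\noindent
We determine which effective conductivities of a three-dimensional polycrystal attain the lower bound of Avellaneda, Cherkaev, Lurie and Milton (1988). The answer holds for every basic crystal and covers all microstructures. There are four main points.
$(1)$ In two explicit coordinates, the attainable part of the bounding surface is a rectangle. In particular, the laminates of Albin, Nesi and Palombaro cannot be improved on this surface.
$(2)$ Saturation of the bound forces extra compactness on the electric fields. This lets us use inequalities of cubic growth, obtained from Morse theory, although the fields are controlled only in $L^2$.
$(3)$ For a uniaxial crystal, only a curve on the surface is attainable.
$(4)$ On the two outer sides of the rectangle, the distribution of the field intensity is independent of the microstructure. It contains a power law, so laminates of infinite rank cannot be replaced by finite ones.
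\end{abstract}

\section{Introduction}

This paper deals with the $H$-limits that can be made from a single conducting crystal in three dimensions. We first recall the setting. Fix
\[
\Sigma=\diag(\sigma_1,\sigma_2,\sigma_3),\qquad \sigma_1\ge\sigma_2\ge\sigma_3>0 .
\]
Let $Y=(0,1)^3$ and let $\langle\cdot\rangle$ denote the mean over $Y$. A periodic polycrystal is a field $A(y)=R(y)^T\Sigma R(y)$ with $R:\R^3\to SO(3)$ measurable and $Y$-periodic. Its homogenized matrix is the symmetric matrix $A^*$ given by
\begin{equation}\label{cell}
\tr(Z^TA^*Z)=\min_{w\in H^1_{\rm per}(Y;\R^3)}
\big\langle \tr\big((Z+\nabla w)^TA(Z+\nabla w)\big)\big\rangle ,\qquad Z\in\R^{3\times3},
\end{equation}
where $(\nabla w)_{ij}=\partial_iw_j$. The \emph{G-closure} $\G$ is the closure of the set of these matrices. Periodicity is no restriction: the $H$-limits of arbitrary sequences $(R^\epsilon)^T\Sigma R^\epsilon$ on a bounded domain are exactly the measurable fields with values in $\G$ almost everywhere \cite{Ra}.

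Let $\theta$ be the unique positive number with $\sum_i\theta/(\theta+\sigma_i)=1$, and put
\begin{equation}\label{SS}
S=\theta(\theta I+\Sigma)^{-1}=\diag(s_1,s_2,s_3),\qquad S^*=\theta(\theta I+A^*)^{-1}.
\end{equation}
Thus $0<s_1\le s_2\le s_3$ and $\tr S=1$. Avellaneda, Cherkaev, Lurie and Milton \cite{ACLM} proved that every $A^*\in\G$ satisfies $\sigma_3I\le A^*\le\sigma_1I$, $\tr A^*\le\tr\Sigma$ and
\begin{equation}\label{L}
\mbox{(Lower Trace Bound L)}\qquad \tr S^*\le1 .
\end{equation}
An equivalent form of L is $\det A^*-\theta^2\tr A^*-2\theta^3\ge0$. Our question is which points of the surface $\tr S^*=1$ belong to $\G$.

Earlier work on this question consists mainly of constructions. For a uniaxial crystal, the sphere assemblage of Schulgasser \cite{Sch} attains the isotropic point \cite{ACLM}. Nesi and Milton \cite{NM} introduced the matrix $S$ and recast the question as a differential inclusion. With laminates of infinite rank they reached the isotropic point for every crystal, and a two-dimensional part of the surface for biaxial ones; see also \cite{N}. Albin, Nesi and Palombaro \cite{ANP} found a strictly larger attainable set $\mathcal L(S)$, and then proved it stable under lamination \cite{ANP2}. They list as open the exact characterization of the attainable set and the relation of $\mathcal L(S)$ to the rank-one convex hull. They also point to the lack of outer bounds, even for uniaxial crystals and for exact solutions \cite[Section 1]{ANP}. We answer these questions. The description of $\G$ away from the surface $\tr S^*=1$ is not addressed here.

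Let us explain the main points of the argument.

The first is the strategy, which comes from Ghosh and Vanninathan \cite{GV}. For two isotropic phases, they show that equality in a trace bound gives the fields a compactness property that general microstructures lack. They then use it to pass to the limit in a \emph{second} energy, which the $H$-limit does not control. We do the same for polycrystals. The compactness property is now the differential inclusion of \cite{NM} (Theorem \ref{compact}). The second energy is a family of integrands which are not quadratic.

The second point is the choice of these integrands. \v Sver\'ak \cite{Sv} showed that the functions $F_j(X)=|\det X|\,\mathbf 1_{\{{\rm index}\,X=j\}}$ are quasiconvex on symmetric matrices. We use the difference $F_1-F_0$, whose quasiconvexity expresses a strong Morse inequality. Applied to $X-cI$, it detects the middle eigenvalue of $X$. A Mellin transform in $c$ then produces a quadratic polynomial, whose two roots give our bounds. In the plane, Guerra \cite{Gu} has recently combined Morse theory with the Mellin representation of \cite{BM} to treat the Burkholder function on symmetric matrices.

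The third point is integrability. The integrands have cubic growth, the fields are bounded only in $L^2$, and their sign is not known in advance. We show that the sign cannot oscillate. The potentials are then almost monotone, which supplies the missing third moment.

The paper is arranged as follows. Section \ref{s2} contains the compactness property and the two coordinates. Section \ref{s3} recalls an explicit example. The results are stated in Section \ref{s4}. Attainability is proved in Section \ref{s5} and the bounds in Section \ref{s6}. Section \ref{s7} gives two applications.

\section{Saturation of the trace bound and its properties}\label{s2}

For a $3\times3$ matrix $F$ we write $|F|$ for the Euclidean norm, and
\[
i_1(F)=\tr F,\qquad i_2(F)=\tfrac12\big((\tr F)^2-\tr F^2\big),\qquad i_3(F)=\det F .
\]
These invariants are null Lagrangians; in particular they are affine along rank-one lines. The eigenvalues of a symmetric matrix $X$ are ordered as $\lambda_1(X)\le\lambda_2(X)\le\cdots$. We write $X>0$ if $X$ is symmetric and positive definite, and then set $\widehat X=X/\lambda_2(X)$. Finally,
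\[
K=\{rR^T\hS R:\ r\in\R,\ R\in SO(3)\},
\]
and $K^+$ is the part of $K$ with $r\ge0$. For $X\in K$ we have $r=s_2\tr X$. We call $r$ the \emph{intensity} of $X$.

\subsection{Compactness}

For symmetric $A$, define the translated energy
\[
Q_A(F)=\tr(F^TAF)-2\theta\, i_2(F).
\]
The following computation goes back to \cite{ACLM,NM}.

\begin{lemma}\label{transl}
There is $c_0>0$ such that $Q_{R^T\Sigma R}(F)\ge c_0|F-(\tr F)R^TSR|^2$ for all $F\in\R^{3\times3}$ and $R\in SO(3)$.
\end{lemma}

\begin{proof}
After conjugating $F$, we may take $R=I$. Since $\sigma_i+\theta=\theta/s_i$ and $\sum_is_i=1$,
\[
Q_\Sigma(F)=\theta\sum_i\frac{(F_{ii}-s_i\tr F)^2}{s_i}
+\sum_{i<j}\big(\sigma_iF_{ij}^2+2\theta F_{ij}F_{ji}+\sigma_jF_{ji}^2\big).
\]
For $i\ne j$ we have $s_i+s_j<1$, and so $\sigma_i\sigma_j=\theta^2(1-s_i)(1-s_j)/(s_is_j)>\theta^2$. Each form in the last sum is therefore positive definite.
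\end{proof}

As $i_2$ is a null Lagrangian, \eqref{cell} can be written
\begin{equation}\label{Qcell}
Q_{A^*}(Z)=\min_w\,\langle Q_A(Z+\nabla w)\rangle .
\end{equation}
Hence $Q_{A^*}\ge0$ for all $A^*\in\G$. The bound L follows from this and the identity
\begin{equation}\label{QS}
Q_{A^*}(S^*)=\theta\,\tr S^*\,(1-\tr S^*).
\end{equation}

\begin{remark}\label{kernel}
Let $A^*\in\G$, $X>0$ and $Q_{A^*}(X)=0$. Then $X$ minimizes $Q_{A^*}$, so $(A^*+\theta I)X=\theta(\tr X)I$. That is, $S^*=X/\tr X$.
\end{remark}

\begin{definition}\label{law}
A sequence $F_n=T+\nabla w_n$, with $T\in\R^{3\times3}$ and $w_n\in H^1_{\rm per}(Y;\R^3)$, is \emph{admissible} if it is bounded in $L^2(Y)$ and $\dist(F_n,K)\to0$ in measure. Along a subsequence, there is then a probability measure $\mu$ such that
\[
\langle g(F_n)\rangle\to\int g\,d\mu\qquad\mbox{for all bounded continuous }g .
\]
We call $\mu$ a \emph{limit law with mean $T$}. Its image $\nu$ under $X\mapsto s_2\tr X$ is the \emph{intensity law}.
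\end{definition}

A limit law is carried by $K$ and has a finite second moment. By equi-integrability, the convergence above also holds for continuous $g$ of linear growth. In particular $T=\int X\,d\mu$, and $T$ is symmetric.

\begin{theorem}[Compactness]\label{compact}
Let $A_n=R_n^T\Sigma R_n$ be periodic polycrystals with $A_n^*\to A^*$, and suppose that $\tr S^*=1$. Put $T=S^*/\lambda_2(S^*)$, and let $F_n=T+\nabla w_n$ be the minimizing field in \eqref{cell} for $A_n$. Then $F_n$ is admissible, and
\begin{equation}\label{strong}
F_n-(\tr F_n)R_n^TSR_n\to0\quad\mbox{strongly in }L^2(Y).
\end{equation}
\end{theorem}

\begin{proof}
Ellipticity gives the $L^2$ bound. By \eqref{Qcell} and \eqref{QS},
$\langle Q_{A_n}(F_n)\rangle=Q_{A_n^*}(T)\to Q_{A^*}(T)=0$. Now apply Lemma \ref{transl}.
\end{proof}

\subsection{The parameters $\alpha$ and $\beta$}

For $X>0$, put $a=1-\lambda_1/\lambda_2$, $b=\lambda_3/\lambda_2-1$ and $z=2(b-a)+ab$. Define
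\begin{equation}\label{ab}
\alpha(X)=\frac{\sqrt{z^2+24ab}-z}{12},\qquad
\beta(X)=\frac{\sqrt{z^2+24ab}+z}{12},
\end{equation}
and
\[
q_X(p)=\big(1-\alpha(X)p\big)\big(1+\beta(X)p\big).
\]

\begin{lemma}\label{param}
We have $0\le\alpha(X)<\frac13$, $\beta(X)\ge0$ and
\begin{equation}\label{inv}
i_k(\widehat X)=\binom3k\,q_X(k),\qquad k=1,2,3 .
\end{equation}
Thus the pair $(\alpha(X),\beta(X))$ determines the eigenvalues of $X$ up to a common factor.
\end{lemma}

\begin{proof}
Both numbers are nonnegative because $ab\ge0$. From \eqref{ab}, $q_X(p)=1+zp/6-abp^2/6$. Hence
\[
3q_X(1)=3+b-a,\qquad 3q_X(2)=3+2(b-a)-ab,\qquad q_X(3)=(1-a)(1+b).
\]
These are the invariants of $\diag(1-a,1,1+b)$. Finally, $q_X(3)>0$ gives $\alpha(X)<\frac13$.
\end{proof}

By \eqref{inv}, if $\alpha(X)=0$ then $\widehat X$ has eigenvalues $1,1,1+3\beta(X)$. If $\beta(X)=0$, they are $1-3\alpha(X),1,1$. From now on we abbreviate
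\[
\alpha=\alpha(S),\qquad\beta=\beta(S),\qquad\alpha^*=\alpha(S^*),\qquad\beta^*=\beta(S^*),
\]
and we read $1/0$ as $\infty$.

\section{Uniaxial Case}\label{s3}

The assemblage of \cite{Sch} shows what the parameters mean. Suppose that $\hS$ has eigenvalues $1,1,1+3\gamma$, so that $\gamma>-\frac13$ and $q_S(p)=1+\gamma p$. In the unit ball, orient the axis of the crystal radially and take $u(x)=|x|^{3\gamma}x$. Then $u\in H^1$, $u(x)=x$ on the sphere, and
\[
\nabla u=|x|^{3\gamma}\Big(I+3\gamma\frac{x\otimes x}{|x|^2}\Big),\qquad Q_A(\nabla u)=0 .
\]
Fill $Y$, up to a null set, with disjoint scaled copies of this ball. Then $Q_{A^*}(I)=0$, so $S^*=I/3$ by Remark \ref{kernel}. The intensity $r=|x|^{3\gamma}$ has the moments
\[
\langle r^p\rangle=\frac1{1+\gamma p}=\frac{q_{S^*}(p)}{q_S(p)}\qquad\mbox{as long as }1+\gamma p>0 .
\]
So the root of $q_S$ is a critical exponent of integrability. We shall see that, for every crystal, the same quotient bounds the high and the negative moments of every intensity law.

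\section{Statement of Main Results}\label{s4}

\subsection{Optimal Bounds on the surface $\tr S^*=1$}

\begin{theorem}[Optimality]\label{main}
Let $A^*>0$ satisfy $\tr S^*=1$. The following statements are equivalent.
\begin{enumerate}
\item $A^*\in\G$.
\item $A^*$ is a limit of finite-rank laminates of the crystal $\Sigma$.
\item The two bounds below hold:
\[
\mbox{\rm\bf Bound B1:}\quad\alpha^*\le\alpha,\qquad\qquad
\mbox{\rm\bf Bound B2:}\quad\beta^*\le\beta .
\]
\end{enumerate}
\end{theorem}

The new implication is $(1)\Rightarrow(3)$. For a biaxial crystal, the rectangle in (3) is the set constructed in \cite{ANP}; see Remark \ref{ANPset}.

\begin{corollary}[Uniaxial crystals]
If $\sigma_1=\sigma_2$, then a matrix $A^*>0$ with $\tr S^*=1$ lies in $\G$ if and only if the eigenvalues of $S^*$ are $t,t,1-2t$ with $s_1\le t\le\frac13$. If $\sigma_2=\sigma_3$, the same holds with $\frac13\le t\le s_3$.
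\end{corollary}

Indeed, $\alpha=0$ in the first case and $\beta=0$ in the second, so the rectangle reduces to a segment.

\begin{example}
Let $\Sigma=\diag(5,2,1)$. Then $\theta=1$, $S=\diag(\frac16,\frac13,\frac12)$ and
\[
\alpha=\frac{\sqrt{97}-1}{48},\qquad\beta=\frac{\sqrt{97}+1}{48}<\frac14 .
\]
The matrix $A^*=\diag(\frac{11}4,\frac{11}4,\frac87)$ satisfies L with equality and the other bounds of \cite{ACLM} quoted above strictly. However $\beta^*=\frac14$. Since $\G$ is closed, no polycrystal has its homogenized matrix in some neighbourhood of $A^*$.
\end{example}

\subsection{Optimal Bounds on the fields}

\begin{theorem}\label{fields}
Let $T>0$ with $\lambda_2(T)=1$, and let $\nu$ be the intensity law of a limit law with mean $T$.
\begin{enumerate}
\item The measure $\nu$ is carried by $(0,\infty)$, and
\begin{equation}\label{moments}
\int r^p\,d\nu\le\frac{q_T(p)}{q_S(p)}\qquad
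\mbox{for }p\in\Big(-\frac1\beta,0\Big)\cup\Big(3,\frac1\alpha\Big).
\end{equation}
Moreover $\alpha(T)\le\alpha$ and $\beta(T)\le\beta$.
\item If $\alpha,\beta>0$, $\alpha(T)=\alpha$ and $\beta(T)=t\beta$, then
\[
\nu=t\,\delta_1+\frac{1-t}{\beta}\,r^{1/\beta-1}\mathbf 1_{(0,1)}(r)\,dr .
\]
\item If $\alpha,\beta>0$, $\alpha(T)=t\alpha$ and $\beta(T)=\beta$, then
\[
\nu=t\,\delta_1+\frac{1-t}{\alpha}\,r^{-1/\alpha-1}\mathbf 1_{(1,\infty)}(r)\,dr .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By Theorems \ref{main} and \ref{compact}, the cases (2) and (3) occur for every biaxial crystal and every $t\in[0,1]$. They give equality in \eqref{moments}, and they show that the exponents $-1/\beta$ and $1/\alpha$ are sharp.
\end{remark}

\section{Optimal Microstructures}\label{s5}

Here we prove $(3)\Rightarrow(2)\Rightarrow(1)$ in Theorem \ref{main}. The argument is independent of the constructions in \cite{NM,ANP}, and it treats uniaxial and biaxial crystals together.

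\subsection{Laminated Microstructures}

Let $A$ be the laminate of $A_1,A_2$ with proportions $t,1-t$ and normal $\eta$. Since $i_2$ is affine on rank-one lines, the lamination formula reads
\begin{equation}\label{lam}
Q_A(F)=\min\big\{tQ_{A_1}(F_1)+(1-t)Q_{A_2}(F_2)\big\}.
\end{equation}
The minimum is over all $F_1,F_2$ with $tF_1+(1-t)F_2=F$ and $F_1-F_2=\eta\otimes\xi$ for some $\xi\in\R^3$.

Let $\Gl$ be the closure of the set of finite-rank laminates of the matrices $R^T\Sigma R$. It is compact, invariant under rotations and stable under lamination. Laminates are $H$-limits, so $\Gl\subset\G$. This is $(2)\Rightarrow(1)$. Define
\[
h(F)=\min_{A\in\Gl}Q_A(F).
\]
Then $h\ge0$ and $h(S)=0$. The function $h$ is homogeneous of degree two. It is invariant under conjugation by $SO(3)$, and hence by $O(3)$. It is also convex along rank-one lines: given rank-one connected $F_1,F_2$, apply \eqref{lam} with minimizers $A_1,A_2$ for $h(F_1),h(F_2)$.

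\subsection{Saturation of the bounds B1 and B2}

For $\gamma,\kappa>-\frac13$, put
\[
U=\diag(1,1,1+3\gamma),\qquad\eta=\big(\sqrt2,\,0,\,\sqrt{1+3\gamma}\big),\qquad
M(\gamma,\kappa)=U+\kappa\,\eta\otimes\eta .
\]
The matrix $M(\gamma,\kappa)$ has the eigenvalue $1$ in the direction $e_2$. The remaining $2\times2$ block has trace $3(1+\gamma)(1+\kappa)-1$ and determinant $(1+3\gamma)(1+3\kappa)$. Therefore
\begin{equation}\label{Minv}
i_k\big(M(\gamma,\kappa)\big)=\binom3k(1+k\gamma)(1+k\kappa),\qquad k=1,2,3 .
\end{equation}
In particular, $M(\gamma,\kappa)$ and $M(\kappa,\gamma)$ are orthogonally conjugate.

\begin{lemma}\label{slide}
If $h(M(\gamma,\kappa))=0$, then $h(M(\gamma,t\kappa))=0$ for all $t\in[0,1]$.
\end{lemma}

\begin{proof}
By rank-one convexity, it is enough to show that $h(U)=0$. We use a differentiability argument in the spirit of \cite{BKK}. Choose $A\in\Gl$ with $h(U)=Q_A(U)$, and let $\Lambda$ be the gradient of $Q_A$ at $U$.

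Let $D$ have rank one. The convex function $t\mapsto h(U+tD)$ lies below the smooth function $t\mapsto Q_A(U+tD)$ and touches it at $t=0$. So it is differentiable at $0$ with derivative $\Lambda:D$, and
\[
h(U+D)\ge h(U)+\Lambda:D .
\]
The exchange of $e_1$ and $e_2$ leaves both $U$ and $h$ unchanged, and so does the reflection $e_3\mapsto-e_3$. Comparing derivatives in the directions $e_i\otimes e_j$, we get $\Lambda_{11}=\Lambda_{22}$ and $\Lambda_{13}=\Lambda_{31}=0$. Hence
\[
\Lambda:(\eta\otimes\eta)=2\Lambda_{11}+(1+3\gamma)\Lambda_{33}=\Lambda:U=2Q_A(U)=2h(U).
\]
Thus $0=h(M(\gamma,\kappa))\ge(1+2\kappa)h(U)$. Since $1+2\kappa>0$, we conclude that $h(U)=0$.
\end{proof}

\begin{proof}[Proof of $(3)\Rightarrow(2)$]
By \eqref{inv} and \eqref{Minv}, $\hS$ is conjugate to $M(\beta,-\alpha)$, so $h$ vanishes there. Lemma \ref{slide} and B1 give
\[
h\big(M(-\alpha^*,\beta)\big)=h\big(M(\beta,-\alpha^*)\big)=0 .
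\]
Lemma \ref{slide} and B2 then give $h(M(-\alpha^*,\beta^*))=0$. This last matrix is conjugate to $S^*/\lambda_2(S^*)$. So $Q_A(S^*)=0$ for some $A\in\Gl$. Since $\tr S^*=1$, Remark \ref{kernel} shows that $A=A^*$.
\end{proof}

\begin{remark}\label{ANPset}
Let $s_1<s_2<s_3$. At the corners $(0,\beta)$ and $(\alpha,0)$ of the rectangle, $S^*$ has a double eigenvalue $t$, equal to $s_2(1-\alpha)$ and $s_2(1+\beta)$ respectively. By \eqref{inv}, its third eigenvalue is $s_1s_3t/\big(s_2(3t-2s_2)\big)$. These are the two uniaxial points of \cite{ANP}. The sides $\beta^*=\beta$ and $\alpha^*=\alpha$ are the rank-one curves joining them to $S$, which bound the set $\mathcal L(S)$ of that paper.
\end{remark}

\section{Proof of Optimal Bounds}\label{s6}

\subsection{An inequality from Morse theory}

For a symmetric $N\times N$ matrix $X$, $N\ge2$, define
\[
\Gamma(X)=\begin{cases}-\det X&\mbox{if }\lambda_2(X)>0,\\ 0&\mbox{otherwise.}\end{cases}
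\]
This function is continuous. At an invertible $X$ it equals $-|\det X|$, $|\det X|$ or $0$, according as the index of $X$ (the number of negative eigenvalues) is $0$, $1$ or larger.

We use the Morse relations in the following form; see \cite{Pa} and \cite[Chapter I, Section 4]{Ch}. Let $f\in C^\infty(\R^N)$ satisfy $|\nabla f(x)|\to\infty$ as $|x|\to\infty$, so that the Palais--Smale condition holds. Suppose that all critical points of $f$ are nondegenerate, with values in $(-L,L)$. Let $n_j$ be the number of those of index $j$, and let $b_j=\dim H_j(\{f\le L\},\{f\le-L\};\R)$. Then
\begin{equation}\label{morse}
\sum_j(n_j-b_j)t^j=(1+t)\Pi(t),
\end{equation}
where the polynomial $\Pi$ has nonnegative integer coefficients. In particular $n_1-n_0\ge b_1-b_0$. If $f$ has just one critical point, then $\Pi=0$, as one sees by putting $t=1$.

The next lemma is a variant of the theorem of \cite{Sv}. For $N=2$ it is contained in that theorem, because then $\Gamma=F_2-\det$.

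\begin{lemma}\label{qc}
For every symmetric $N\times N$ matrix $Z$ and every smooth $\mathbb Z^N$-periodic function $\phi$,
\begin{equation}\label{qcineq}
\int_{(0,1)^N}\Gamma(Z+D^2\phi)\,dx\ge\Gamma(Z).
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume that $Z$ is invertible.

\textbf{Step 1: (Compact support).} Suppose instead that $\phi$ is smooth with compact support in an open ball $B$. For $\xi\in\R^N$ put
\[
f^0_\xi(x)=\tfrac12Zx\cdot x-\xi\cdot x,\qquad f_\xi=f^0_\xi+\phi .
\]
By Sard's theorem, for almost every $\xi$ all critical points of $f_\xi$ are nondegenerate. Fix such a $\xi$, and take $L$ larger than the maxima of $|f_\xi|$ and $|f^0_\xi|$ on $\overline B\cup\{Z^{-1}\xi\}$. The two functions then have the same sublevel sets at the levels $\pm L$, and hence the same numbers $b_j$. As $f_\xi^0$ has one critical point, \eqref{morse} gives
\[
n_1(f_\xi)-n_0(f_\xi)\ge b_1-b_0=n_1(f^0_\xi)-n_0(f^0_\xi).
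\]
The functions agree near every point outside $B$. So the inequality between the two outer terms remains true when we count only critical points in $B$. Integrating it in $\xi$ and using the area formula for $x\mapsto Zx+\nabla\phi(x)$ and $x\mapsto Zx$, we obtain
\[
\int_B\big(\Gamma(Z+D^2\phi)-\Gamma(Z)\big)\,dx\ge0 .
\]

\textbf{Step 2: (Periodic case).} For integers $\ell\ge3$, take cut-off functions $\zeta_\ell$ supported in $(0,\ell)^N$, equal to one on $(1,\ell-1)^N$, and uniformly bounded in $C^2$. Apply Step 1 to $\zeta_\ell\phi$, divide by $\ell^N$ and let $\ell\to\infty$.
\end{proof}

We say that a continuous function on symmetric $3\times3$ matrices is \emph{quasiconvex on Hessians} if it satisfies \eqref{qcineq}, with $N=3$, in place of $\Gamma$. For every $c\in\R$, the following functions have this property:
\begin{equation}\label{list}
\Gamma(X-cI),\qquad\pm\det(X-cI),\qquad\Gamma(-X').
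\end{equation}
Here $X'$ is the upper left $2\times2$ block of $X$. For the last function, apply Lemma \ref{qc} with $N=2$ on each plane $x_3=\mbox{const}$.

\subsection{Sign and integrability of limit laws}

Throughout this subsection, $\mu$ is the limit law of an admissible sequence $F_n=T+\nabla w_n$. By density we may take $w_n$ smooth. Let $\M$ be the Hardy--Littlewood maximal operator on $\R^3$. For periodic $f\ge0$ it satisfies
\begin{equation}\label{weak}
|\{y\in Y:\M f(y)>L\}|\le\frac CL\int_{Y\cap\{f>L/2\}}f\,dy .
\end{equation}
The first lemma is a known type of result on gradient Young measures (cf.\ \cite{Kr}). We give the proof, which uses the truncation of \cite{AF}.

\begin{lemma}\label{jensen}
Let $m\in\{2,3\}$ and $\int|X|^m\,d\mu<\infty$. There are smooth periodic $\phi_j$ such that $T+D^2\phi_j$ has the limit law $\mu$ and $|D^2\phi_j|^m$ is equi-integrable. Consequently
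\[
\int g\,d\mu\ge g(T)
\]
whenever $g$ is quasiconvex on Hessians and $|g(X)|\le C(1+|X|^m)$.
\end{lemma}

\begin{proof}
On the periodic set $\{\M|\nabla w_n|\le L\}$, the map $w_n$ is $CL$-Lipschitz and $|\nabla w_n|\le L$. McShane's formula extends it from this set to a periodic $CL$-Lipschitz map $w_n^L$; if the set is empty, take $w_n^L=0$. In $Y$ we have $\nabla w_n^L=\nabla w_n$ almost everywhere outside $E_n^L=Y\cap\{\M|\nabla w_n|>L\}$. By \eqref{weak} and the moment hypothesis,
\[
\limsup_n|E_n^L|\le\frac CL\int\Big(|X-T|-\frac L4\Big)_+d\mu=o(L^{-m})\qquad\mbox{as }L\to\infty .
\]
Also
\[
\langle|\nabla w_n^L|^m\rangle\le\big\langle\min(|\nabla w_n|,L)^m\big\rangle+CL^m|E_n^L| .
\]
So there is a diagonal sequence $v_j=w_{n_j}^{L_j}$ such that $T+\nabla v_j$ has the limit law $\mu$ and
\[
\limsup_j\langle|\nabla v_j|^m\rangle\le\int|X-T|^m\,d\mu .
\]
These two facts imply that $|\nabla v_j|^m$ is equi-integrable.

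The skew part of $\nabla v_j$ tends to zero in measure, because $T$ and the elements of $K$ are symmetric. Hence it tends to zero in $L^m$. Let $\phi_j$ be a periodic solution of $\Delta\phi_j={\rm div}\,v_j$. Then $\Delta(v_j-\nabla\phi_j)=-{\rm curl}\,{\rm curl}\,v_j$, and the Calder\'on--Zygmund estimate gives $\nabla v_j-D^2\phi_j\to0$ in $L^m$. A mollification makes $\phi_j$ smooth. Finally, $g(T)\le\langle g(T+D^2\phi_j)\rangle\to\int g\,d\mu$.
\end{proof}

\begin{lemma}[Sign]\label{sign}
If $T_{11}\ge0$, then $\mu$ is carried by $K^+$.
\end{lemma}

\begin{proof}
The function $g(X)=\Gamma(-X')$ has quadratic growth. It vanishes on $K^+$ and is strictly negative on $K\setminus K^+$. Since $-T'$ is not positive definite, $g(T)\ge0$. Lemma \ref{jensen} with $m=2$ gives $\int g\,d\mu\ge0$, and so $\mu(K\setminus K^+)=0$.
\end{proof}

\begin{lemma}[Third moment]\label{third}
If $\mu$ is carried by $K^+$, then $\int|X|^3\,d\mu<\infty$.
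\end{lemma}

\begin{proof}
\textbf{Step 1: (Almost monotonicity).} Put $u_n(x)=Tx+w_n(x)$, $d_n=\dist(F_n,K^+)$ and $\delta=s_1/s_3\le1$. By hypothesis $\langle d_n\rangle\to0$. Let $|e|=1$ and $|\xi-e|\le\delta$. For $X\in K^+$ we have $\xi\cdot Xe\ge\lambda_1(X)-\delta\lambda_3(X)=0$. Hence
\[
\xi\cdot F_ne\ge-2d_n .
\]
Given $x\ne x'$, write $x'-x=2\rho e$ with $\rho>0$ and $|e|=1$. For $\xi\in B(e,\delta)$, put $\xi'=2e-\xi\in B(e,\delta)$. Integrating along the broken line from $x$ to $x'$ through $x+\rho\xi=x'-\rho\xi'$, we get
\[
(u_n(x')-u_n(x))\cdot e\ge-2\rho\int_0^1\big(d_n(x+t\rho\xi)+d_n(x'-t\rho\xi')\big)\,dt .
\]
Now average over $\xi$. The point $x+t\rho\xi$ runs through a ball of radius $t\rho\delta$ inside $B(x,2t\rho)$, and likewise at $x'$. Thus
\begin{equation}\label{mono}
(u_n(x')-u_n(x))\cdot e\ge-\frac8{\delta^3}\,|x'-x|\,\big(\M d_n(x)+\M d_n(x')\big).
\end{equation}

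\textbf{Step 2: (Area formula).} Let $\Omega_n=\{\M d_n\le\delta^3/32\}$. This set is periodic, and $|Y\setminus\Omega_n|\to0$ by \eqref{weak}. For $x,x'\in\Omega_n$, the right side of \eqref{mono} is at least $-\frac12|x'-x|$. So $V_n(x)=x+u_n(x)$ is injective on $\Omega_n$.

The matrix $T=\int X\,d\mu$ is positive semidefinite, and $V_n(x+k)=V_n(x)+(I+T)k$ for $k\in\mathbb Z^3$. The translates of $V_n(\Omega_n\cap Y)$ by the lattice $(I+T)\mathbb Z^3$ are therefore disjoint. Consequently
\[
\int_{\Omega_n\cap Y}|\det(I+F_n)|\,dy=|V_n(\Omega_n\cap Y)|\le\det(I+T).
\]
For each $L>0$, this gives
\[
\big\langle\min(|\det(I+F_n)|,L)\big\rangle\le\det(I+T)+L|Y\setminus\Omega_n| .
\]
Letting $n\to\infty$ and then $L\to\infty$, we obtain $\int|\det(I+X)|\,d\mu\le\det(I+T)$. On $K^+$ we have $\det(I+X)\ge\det X=|X|^3\det S/|S|^3$, which finishes the proof.
\end{proof}

\subsection{Bounds B1 and B2}

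\begin{proof}[Proof of Theorem \ref{fields}]
\textbf{Step 1: (A family of inequalities).} By Lemmas \ref{sign} and \ref{third}, $\nu$ is carried by $[0,\infty)$ and has a finite third moment. Lemma \ref{jensen} thus applies with $m=3$ to the functions \eqref{list}. Put $\widetilde\Gamma=\Gamma+\det$. For every $c>0$,
\begin{equation}\label{defect}
\begin{aligned}
0\le\D(c):&=\int\Gamma(r\hS-cI)\,d\nu(r)-\Gamma(T-cI)\\
&=\int\widetilde\Gamma(r\hS-cI)\,d\nu(r)-\widetilde\Gamma(T-cI).
\end{aligned}
\end{equation}
For $X>0$, let $P_X(c)=\det(cI-\widehat X)$. If $r>0$, the middle eigenvalue of $r\widehat X$ is $r$, so
\begin{equation}\label{GP}
\Gamma(r\widehat X-cI)=r^3P_X(c/r)\,\mathbf 1_{\{c<r\}},\qquad
\widetilde\Gamma(r\widehat X-cI)=-r^3P_X(c/r)\,\mathbf 1_{\{c>r\}} .
\end{equation}
For $r=0$ the two values are $0$ and $-c^3$. In absolute value, the first expression is at most $Cr^3$ and the second at most $Cc^3$. These bounds justify the uses of Fubini's theorem below.

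Define
\begin{equation}\label{Phi}
\Phi_X(p)=\frac1p-\frac{i_1(\widehat X)}{p-1}+\frac{i_2(\widehat X)}{p-2}-\frac{i_3(\widehat X)}{p-3}
=-\frac{6\,q_X(p)}{p(p-1)(p-2)(p-3)} .
\end{equation}
The second equality follows from \eqref{inv} by comparing residues. For $p\notin[0,3]$, the numbers $\Phi_X(p)$ and $q_X(p)$ have opposite signs. Termwise integration gives
\[
\Phi_X(p)=\int_0^1P_X(c)c^{p-4}\,dc\quad(p>3),\qquad
\Phi_X(p)=-\int_1^\infty P_X(c)c^{p-4}\,dc\quad(p<0).
\]

\textbf{Step 2: (High moments).} Let $p>3$ and $J_+(s)=\int_0^sP_S(c)c^{p-4}\,dc$. For $L\ge1$, the first line of \eqref{defect} and \eqref{GP} give
\begin{equation}\label{plus}
0\le\int_0^L\D(c)c^{p-4}\,dc
=\Phi_S(p)\int_{[0,L]}r^p\,d\nu+\int_{(L,\infty)}r^pJ_+(L/r)\,d\nu-\Phi_T(p).
\end{equation}
The roots of $P_S$ are $s_1/s_2\le1\le s_3/s_2$. So $J_+$ is strictly decreasing on $(0,s_1/s_2)$ and strictly increasing on $(s_1/s_2,1)$. Also $J_+(0)=0$ and $J_+(1)=\Phi_S(p)$. Hence
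\begin{equation}\label{Jplus}
J_+<0\ \mbox{ on }(0,1)\qquad\mbox{whenever }q_S(p)\ge0 .
\end{equation}
For $3<p<1/\alpha$ we may thus drop the term containing $J_+$ from \eqref{plus}. By \eqref{Phi}, what remains is $q_S(p)\int_{[0,L]}r^p\,d\nu\le q_T(p)$. Letting $L\to\infty$ proves \eqref{moments} in this range.

\textbf{Step 3: (Negative moments).} Let $p<0$ and $J_-(s)=-\int_s^\infty P_S(c)c^{p-4}\,dc$. For $0<\ell\le1$, the second line of \eqref{defect} gives
\begin{equation}\label{minus}
\begin{aligned}
0\le\int_\ell^\infty\D(c)c^{p-4}\,dc
={}&\Phi_S(p)\int_{[\ell,\infty)}r^p\,d\nu+\int_{(0,\ell)}r^pJ_-(\ell/r)\,d\nu\\
&+\nu(\{0\})\frac{\ell^p}p-\Phi_T(p).
\end{aligned}
\end{equation}
The function $J_-$ is strictly decreasing on $(1,s_3/s_2)$ and strictly increasing on $(s_3/s_2,\infty)$. Also $J_-(1)=\Phi_S(p)$ and $J_-(\infty)=0$. Hence
\begin{equation}\label{Jminus}
J_-<0\ \mbox{ on }(1,\infty)\qquad\mbox{whenever }q_S(p)\ge0 .
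\end{equation}
For $-1/\beta<p<0$, the first three terms on the right of \eqref{minus} are nonpositive. Since $\ell^p/p\to-\infty$ as $\ell\to0$, we must have $\nu(\{0\})=0$. Dropping the term containing $J_-$ and letting $\ell\to0$, we obtain \eqref{moments} in this range too.

\textbf{Step 4: (The two bounds).} By \eqref{moments}, $q_T$ is strictly positive on $(3,1/\alpha)$ and on $(-1/\beta,0)$. If $\alpha(T)>\alpha$, then the root $1/\alpha(T)$ of $q_T$ lies in the first interval, by Lemma \ref{param}. If $\beta(T)>\beta$, then the root $-1/\beta(T)$ lies in the second. Both are impossible, and (1) is proved.

\textbf{Step 5: (Cases of equality).} Under the hypotheses of (2), take $p=1/\alpha$ and $L=1$ in \eqref{plus}. Then $\Phi_S(p)=\Phi_T(p)=0$. By \eqref{Jplus}, it follows that $\nu((1,\infty))=0$ and that $\D=0$ almost everywhere on $(0,1)$. The identity in \eqref{plus} holds for every $p>3$, and with $L=1$ it now says
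\[
\int r^p\,d\nu=\frac{q_T(p)}{q_S(p)}=t+\frac{1-t}{1+\beta p},\qquad p>3,\quad p\ne1/\alpha .
\]
The measure in (2) has the same moments. A measure on $(0,\infty)$ is determined by its Mellin transform on an open interval where the transform is finite. This proves (2).

For (3), take $p=-1/\beta$ and $\ell=1$ in \eqref{minus}. By \eqref{Jminus}, $\nu((0,1))=0$ and $\D=0$ almost everywhere on $(1,\infty)$. Hence
\[
\int r^p\,d\nu=t+\frac{1-t}{1-\alpha p},\qquad p<0,\quad p\ne-1/\beta ,
\]
which identifies $\nu$ in the same way.
\end{proof}

\begin{proof}[Proof of $(1)\Rightarrow(3)$ in Theorem \ref{main}]
Theorem \ref{compact} provides a limit law with mean $T=S^*/\lambda_2(S^*)$. Since $\alpha(T)=\alpha^*$ and $\beta(T)=\beta^*$, part (1) of Theorem \ref{fields} gives B1 and B2.
\end{proof}

\section{Applications}\label{s7}

\subsection{Application to a Differential Inclusion}

Every positive diagonal matrix $S$ of trace one comes from a crystal, namely $\Sigma=S^{-1}-I$. Our results therefore solve the inclusion $\nabla u\in K$ in the approximate sense studied in \cite{ANP}. Put
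\[
\mathcal H=\{0\}\cup\{\pm X:\ X>0,\ \alpha(X)\le\alpha,\ \beta(X)\le\beta\}.
\]

\begin{theorem}\label{hull}
Each of the following sets equals $\mathcal H$:
\begin{enumerate}
\item the zero set of the rank-one convex envelope of $\dist^2(\cdot,K)$;
\item the zero set of the quasiconvex envelope of $\dist^2(\cdot,K)$;
\item the set of means of admissible sequences;
\item the set of means of admissible sequences with $|F_n|^2$ equi-integrable, called $K^{app}(S)$ in \cite{ANP}.
\end{enumerate}
\end{theorem}

\begin{proof}
Call these sets $\mathcal H_1,\dots,\mathcal H_4$. Let $f$ be the rank-one convex envelope of $c_0\dist^2(\cdot,K)$. By Lemma \ref{transl}, $f\le Q_A$ for $A=R^T\Sigma R$. By \eqref{lam}, this inequality is preserved under lamination, so $0\le f\le h$. Section \ref{s5} shows that $h=0$ on $\mathcal H$. Thus $\mathcal H\subset\mathcal H_1$. Quasiconvex functions are rank-one convex, so $\mathcal H_1\subset\mathcal H_2$.

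If $T\in\mathcal H_2$, there are fields $F_n=T+\nabla w_n$, with $w_n$ periodic, such that $\dist(F_n,K)\to0$ in $L^2$. Since $i_2>0$ on $K\setminus\{0\}$, homogeneity and compactness give constants $c,C>0$ with
\[
c|F|^2\le i_2(F)+C\dist^2(F,K)\qquad\mbox{for all }F .
\]
As $\langle i_2(F_n)\rangle=i_2(T)$, the sequence is bounded in $L^2$. So $\mathcal H_2\subset\mathcal H_3$. Lemma \ref{jensen} with $m=2$ gives $\mathcal H_3=\mathcal H_4$.

Finally, let $T\in\mathcal H_3$. After a change of sign we may assume $T_{11}\ge0$. By Lemma \ref{sign}, either $T=0$ or $T>0$. In the second case we rescale and apply Theorem \ref{fields}. Thus $T\in\mathcal H$.
\end{proof}

\subsection{Application to the Structure of Extremal Polycrystals}

\begin{corollary}
Let $\sigma_1>\sigma_2>\sigma_3$, and let $A^*\in\G$ satisfy $\tr S^*=1$. Suppose that equality holds in exactly one of B1 and B2. Then $A^*$ is not the homogenized matrix of a finite-rank laminate of $\Sigma$. If the equality is in B2, then for every sequence of periodic polycrystals with $A_n^*\to A^*$, the fields of Theorem \ref{compact} satisfy $\|F_n\|_{L^{1/\alpha}(Y)}\to\infty$.
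\end{corollary}

\begin{proof}
Suppose that $A^*$ is a finite-rank laminate, and let $T=S^*/\lambda_2(S^*)$. Applying \eqref{lam} at each stage of the lamination, we split $\delta_T$ finitely many times along rank-one lines. This gives a finitely supported measure $\mu$. Since $Q_{A^*}(T)=0$, Lemma \ref{transl} shows that $\mu$ is carried by $K$. A measure obtained by finitely many such splittings is generated by uniformly Lipschitz maps on $Y$ with the boundary values $Tx$ (see \cite{Mu}). So $\mu$ is a limit law with mean $T$. But by parts (2) and (3) of Theorem \ref{fields}, with $t<1$, its intensity law has a nonzero absolutely continuous part. This is a contradiction.

If the equality is in B2, every subsequence of $F_n$ has a further subsequence whose intensity law is the one in part (3). That law has an infinite moment of order $1/\alpha$. The last assertion follows by lower semicontinuity of moments.
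\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi and N. Fusco. Semicontinuity problems in the calculus of variations. \emph{Arch. Rational Mech. Anal.} 86 (1984), 125--145.

\bibitem{ANP} N. Albin, V. Nesi and M. Palombaro. Differential inclusions and polycrystals. arXiv:2402.06401.

\bibitem{ANP2} N. Albin, V. Nesi and M. Palombaro. Stability under lamination and polycrystalline effective conductivity. arXiv:2512.16787.

\bibitem{ACLM} M. Avellaneda, A. V. Cherkaev, K. A. Lurie and G. W. Milton. On the effective conductivity of polycrystals and a three-dimensional phase-interchange inequality. \emph{J. Appl. Phys.} 63 (1988), 4989--5003.

\bibitem{BM} A. Baernstein II and S. J. Montgomery-Smith. Some conjectures about integral means of $\partial f$ and $\bar\partial f$. In \emph{Complex Analysis and Differential Equations (Uppsala, 1997)}, Uppsala University, 1999.

\bibitem{BKK} J. M. Ball, B. Kirchheim and J. Kristensen. Regularity of quasiconvex envelopes. \emph{Calc. Var. Partial Differential Equations} 11 (2000), 333--359.

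\bibitem{Ch} K.-C. Chang. \emph{Infinite Dimensional Morse Theory and Multiple Solution Problems}. Birkh\"auser, 1993.

\bibitem{GV} T. Ghosh and M. Vanninathan. Convergence relative to a microstructure: properties, optimal bounds and application. arXiv:1608.04603.

\bibitem{Gu} A. Guerra. Quasiconvexity of the Burkholder function on symmetric matrices. arXiv:2608.23388.

\bibitem{Kr} J. Kristensen. Lower semicontinuity in spaces of weakly differentiable functions. \emph{Math. Ann.} 313 (1999), 653--710.

\bibitem{Mu} S. M\"uller. Variational models for microstructure and phase transitions. In \emph{Calculus of Variations and Geometric Evolution Problems}, Lecture Notes in Math. 1713, Springer, 1999, 85--210.

\bibitem{N} V. Nesi. On the G-closure in the polycrystalline problem. \emph{SIAM J. Appl. Math.} 53 (1993), 96--127.

\bibitem{NM} V. Nesi and G. W. Milton. Polycrystalline configurations that maximize electrical resistivity. \emph{J. Mech. Phys. Solids} 39 (1991), 525--542.

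\bibitem{Pa} R. S. Palais. Morse theory on Hilbert manifolds. \emph{Topology} 2 (1963), 299--340.

\bibitem{Ra} U. Raitums. On the local representation of G-closure. \emph{Arch. Rational Mech. Anal.} 158 (2001), 213--234.

\bibitem{Sch} K. Schulgasser. Sphere assemblage model for polycrystals and symmetric materials. \emph{J. Appl. Phys.} 54 (1983), 1380--1382.

\bibitem{Sv} V. \v Sver\'ak. New examples of quasiconvex functions. \emph{Arch. Rational Mech. Anal.} 119 (1992), 293--300.

\end{thebibliography}

\end{document}
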